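\documentclass{amsart}
\usepackage[a4paper, margin=60pt]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand\res{\operatorname{res}}
\newcommand\disc{\operatorname{disc}}
\newcommand\rad{\operatorname{rad}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}

\title{Discriminants, resultants, and Filaseta's irreducibility conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Filaseta's 1986 conjecture that $1+2x+\cdots+mx^{m-1}$ is irreducible over the rationals for every $m\ge2$ is proved. The Gegenbauer polynomials $C_m^{(2)}$, whose zeros solve Gutkin's equation $\tan n\theta=n\tan\theta$, are shown to be irreducible in every degree, apart from the factor $x$ in odd degree. The conjecture that the truncation of $(1+x)^n$ at degree $k\le n-2$ is irreducible is established for all large $n$ and all $k\ge(\log n)^3$. These are all Jacobi polynomials. The proofs divide the product formula for the discriminant between two hypothetical factors, whose resultant then turns out to be larger than its prime factorization allows.
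\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Stieltjes \cite{Stieltjes} and Hilbert \cite{Hilbert} showed that the discriminant of a Jacobi polynomial is a product of linear factors in its parameters. Ismail, Jang, Kim, and Stanton \cite{IJKS} recently extended such evaluations to the whole Askey scheme, and gave versions of the underlying resultant formula for polynomials of type $R_I$. A factored discriminant tells us which primes can ramify in the field generated by a zero. It has therefore been a main tool in the arithmetic of classical polynomials, where the first question is irreducibility over $\QQ$. For Legendre polynomials this question was asked by Stieltjes in 1890. It was answered by Deng \cite{Deng}, and the Galois groups were found by Nguyen-Dang \cite{ND}.

The discriminant of the $n$th Legendre polynomial is divisible by every prime between $n$ and $2n$, and these primes force a large irreducible factor. There are Jacobi polynomials for which no such primes are available. The simplest is the derivative of $1+x+\cdots+x^m$, whose discriminant involves only the primes dividing $m(m+1)$. Filaseta conjectured in 1986 that it is always irreducible. Borisov, Filaseta, Lam, and Trifonov \cite{BFLT} proved this for all but $O(t^{1/3+\epsilon})$ values $m\le t$; see also Borisov \cite{Borisov}. We prove it for every $m$.

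A second problem in \cite{BFLT} comes from Gutkin's work on billiards; see \cite{Gutkin}. It asks whether
\[
 (n-1)(x^{n+1}-1)-(n+1)(x^n-x)
\]
is irreducible once its zeros $\pm1$ are removed. This was shown in \cite{BFLT} for almost all $n$. The polynomial is a form of the Gegenbauer polynomial $C^{(2)}_{n-2}$, the zonal spherical harmonic on $S^5$. We prove the irreducibility for every $n\ge4$, and deduce the analogue of Stieltjes' conjecture for these orthogonal polynomials.

The higher derivatives of $1+x+\cdots+x^m$ are equivalent to the truncated binomial expansions
\[
 P_{n,k}(x)=\sum_{j=0}^k\binom nj x^j,\qquad 1\le k\le n-2,
\]
and these are also conjectured to be irreducible \cite{BFLT,FKP}. Filaseta, Kumchev, and Pasechnik \cite{FKP} treated fixed $k$ and large $n$. Khanduja, Khassa, and Laishram \cite{KKL} and Laishram and Yadav \cite{LY} treated wide ranges with $n\ge2k$. These arguments use primes larger than $k$ that divide one of $n-k,\dots,n$, and there may be none when $k$ is close to $n$. We settle the range $k>n/2$ for all large $n$.

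Our starting point is that the product formula for $\disc(f)$ comes from a formula for $f'$ at each single zero. If $f=gh$, we may multiply it over the zeros of $g$ alone, and this evaluates $\disc(g)\res(g,h)$. Hadamard's inequality then shows that $\res(g,h)$ is large. On the other hand, the $p$-adic zeros of $f$ come in layers that no rational factor can separate. Comparing complex and $p$-adic zeros in this way is due to Borisov \cite{Borisov}; the difficulty lies with the primes whose squares divide the parameters. We give two bounds for their contribution. The first counts the zeros in the inner layers and is effective for small primes. The second shows that the $p$-part of the resultant divides the norm of an algebraic integer of small height, in the spirit of Dobrowolski \cite{Dob}, and is effective for large primes.

The paper is organized as follows. Section~\ref{sec:prelim} introduces layers and proves the first bound, Proposition~\ref{prop:count}. In Section~\ref{sec:trunc} we prove the second bound, Proposition~\ref{prop:norm}. Filaseta's conjecture is Theorem~\ref{thm:main}, and the results on truncated binomials are Theorem~\ref{thm:trunc} and Corollary~\ref{cor:trunc}. The Gegenbauer polynomials are treated in Section~\ref{sec:geg}; see Theorem~\ref{thm:gutkin} and Corollary~\ref{cor:geg}. Three numerical inequalities are verified in Appendix~\ref{sec:app}.

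\section{Preliminaries}\label{sec:prelim}

Throughout, $p$ is a prime, $v=v_p$ is the valuation on $\overline{\QQ}_p$ with $v(p)=1$, and $K$ is the maximal unramified extension of $\QQ_p$. We write $x^+=\max(x,0)$.

\subsection{Resultants and discriminants}

Let $f=gh$, where $g,h\in\ZZ[x]$ are primitive and coprime. We always write
\[
 d=\deg g,\qquad \Delta=\frac1d\log|\res(g,h)|,\qquad
 \delta_p=\frac{\log p}{d}\,v_p(\res(g,h)),
\]
so that $\Delta=\sum_p\delta_p$. In our applications either $f$ is monic or at most one of its $p$-adic zeros is nonintegral. Then $v(\res(g,h))$ is the sum of $v(\alpha-\beta)$ over the pairs of zeros $\alpha$ of $g$ and $\beta$ of $h$ that lie in a common residue disc.

Hadamard's inequality for the Vandermonde determinant gives the following bound.

\begin{lem}\label{lem:had}
If $g$ has degree $d$, leading coefficient $a$, and all its complex zeros in $|x|\le\rho$, then $|\disc(g)|\le |a|^{2d-2}d^d\rho^{d(d-1)}$.
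\end{lem}

\subsection{Layers}

Let $F\in\ZZ[x]$, let $\zeta\in K$ be a root of unity of order prime to $p$, and write $F(\zeta(1+z))=\sum_i b_iz^i$. The zeros of $F$ in the residue disc of $\zeta$ are those with $v(z)>0$.

\begin{defn}
We say that $F$ has the \emph{staircase} $(t_0,\dots,t_s)$ at $\zeta$ if $v(b_{t_j})=s-j$ for $0\le j\le s$, and the points $(t_j,s-j)$ are consecutive vertices of the Newton polygon of $\sum_i b_iz^i$. If $p=2$ and $t_0=0$, we also allow $(t_1,s-1)$ to be the midpoint of the first edge. We put $e_j=t_j-t_{j-1}$.
\end{defn}

Staircases are found from the following property of binomial coefficients.
\begin{equation}\label{eq:obs}
\parbox{0.86\textwidth}{Let $p^\kappa\,\|\,m$ and $\zeta^m=1$, and let $u\in\ZZ[x]$ with $u(\zeta)$ a unit. For $F=u(x)(x^m-1)$ and $0\le j\le\kappa$, the first coefficient of valuation at most $\kappa-j$ is $b_{p^j}$, and its valuation is $\kappa-j$. If $\kappa-j<\mu$, this remains true when $F$ is changed modulo $p^\mu$.}
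\end{equation}

\begin{lem}\label{lem:layers}
If $F$ has the staircase $(t_0,\dots,t_s)$ at $\zeta$, then its zeros in the disc of $\zeta$ can be arranged into a \emph{core} of $t_0$ zeros followed by \emph{layers} $L_1,\dots,L_s$, with these properties. The layer $L_j$ consists of $e_j$ zeros with $v(z)=1/e_j$, and they are conjugate over $K$. If $z\in L_j$ and $z'$ is in the core or in an earlier layer, then $v(z-z')=1/e_j$.
\end{lem}

\begin{proof}
An edge of height one corresponds to an irreducible factor over $K$, and zeros on earlier edges have larger valuation. In the exceptional case, the first edge has height $2$ and length $2e$, where $e=e_1=e_2$. Its residual polynomial, satisfied by the residues of $z^e/2$, is a quadratic with three nonzero coefficients. In characteristic $2$ it has distinct roots. Hence the $2e$ zeros form two factors of degree $e$ over $K$, each with an edge of height one. Zeros of different factors have $z/z'\not\equiv1$, so $v(z-z')=1/e$.
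\end{proof}

From now on $F/f$ has no zeros other than $\pm1$. A layer cannot be shared between $g$ and $h$. If $f$ is monic and $\alpha\in L_j$ is a zero of $g$, then each later layer contributes at most $1$ to $v(h(\alpha))$. Hence
\begin{equation}\label{eq:single}
 v(h(\alpha))\le s-j+\frac{\#\{\text{zeros of $f$ preceding }L_j\}}{e_j}.
\end{equation}

\begin{prop}\label{prop:count}
Let $\kappa\ge1$ and $N>0$, and put $T=N/d$. Assume the following.
\begin{enumerate}
\item In every residue disc containing two or more zeros of $f$, the polynomial $F$ has a staircase with at most $\kappa$ layers and with no zero of $f$ in the core.
\item Each layer $L$ is preceded by at most $|L|$ zeros of $f$.
\item For $1\le i<\kappa$, the number of zeros of $f$ preceding the $i$th layer from the end, summed over these discs, is at most $N/p^i$.
\end{enumerate}
Then
\begin{equation}\label{eq:count}
 \delta_p\le\sum_{i=1}^{\kappa-1}\min(1,T/p^i)\log p.
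\end{equation}
\end{prop}

\begin{proof}
For each layer $L$ of zeros of $f$, count the preceding zeros that belong to the other factor. By Lemma~\ref{lem:layers}, each of them contributes $|L|\cdot|L|^{-1}=1$ to $v(\res(g,h))$, and there are no other contributions. Consider the $i$th layers from the end. Their total count is zero if $i=\kappa$, and is at most $N/p^i$ otherwise. It is also at most $d$. Indeed, if $L$ belongs to $h$, then the zeros counted are zeros of $g$; if $L$ belongs to $g$, then at most $|L|$ zeros are counted.
\end{proof}

\subsection{Numerical inequalities}

For a positive integer $D$ with $\kappa_p=v_p(D)$, and for $p\mid D$, let
\[
 S_p(T,w)=\Bigl(\sum_{i=1}^{\kappa_p-1}\min(1,T/p^i)-w\kappa_p\Bigr)\log p .
\]
Thus \eqref{eq:count} says that $\delta_p-w\kappa_p\log p\le S_p(T,w)$. We also put
\[
 E_p(T)=\sum_{i\ge2}\Bigl(\min(1,T/p^i)-\tfrac25\Bigr)^+\log p,\qquad E(T)=\sum_pE_p(T).
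\]
Directly from the definitions,
\begin{equation}\label{eq:SE}
 S_p(T,\tfrac25)\le\tfrac15\log p+E_p(T),\qquad S_p(T,\tfrac12)\le E_p(T).
\end{equation}
The next lemma is proved in Appendix~\ref{sec:app}.

\begin{lem}\label{lem:num}
\begin{enumerate}
\item Let $2\le T\le9$ and $w=(1-1/T)/2$. If $D$ has a prime factor greater than $7$, then
\[
 \sum_{p\mid D}S_p(T,w)<\log T-\frac{\log2}{T}-0.22 .
\]
\item If $T\ge9$, then $E(T)<0.0924\,T+\log T-1.403$.
\item For $\Lambda\ge0$, let $\mathcal P$ consist of $2$, $3$, and the primes with $\log(1+e^{\Lambda/p})>\frac45\log p$. Then $\sum_{p\in\mathcal P}\log p\le\Lambda/3+2.3$.
\end{enumerate}
\end{lem}

To apply part (1) we use St{\o}rmer's list; see \cite{Lehmer}. If $n>50$ and $n(n-1)$ has no prime factor greater than $7$, then
\begin{equation}\label{eq:stormer}
 n\in\{64,\ 81,\ 126,\ 225,\ 2401,\ 4375\}.
\end{equation}

\section{Truncated binomial polynomials}\label{sec:trunc}

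Let $k,r\ge1$ and $n=k+r+1$. In this section
\begin{equation}\label{eq:f}
 f(y)=\sum_{j=0}^k\binom{r+j}{j}y^{k-j}=\sum_{j=0}^k\binom nj(y-1)^{k-j}.
\end{equation}
The second form shows that $f$ is irreducible if and only if $P_{n,k}$ is. The reciprocal polynomial $x^kf(1/x)$ is the $r$th derivative of $1+x+\cdots+x^{n-1}$ divided by $r!$. It equals the Jacobi polynomial $(-1)^kP_k^{(-k-1,r+1)}(1-2x)$. Being the partial sums of a power series, these polynomials satisfy a recurrence of type $R_I$ in $k$.

\subsection{The discriminant of a factor}

Put $c=(k+1)\binom nr=n(n-1)\cdots(n-r)/r!$. Then
\begin{equation}\label{eq:F}
 F(y):=(y-1)^{r+1}f(y)=y^n-\sum_{j=0}^r\binom nj(y-1)^j=y^n-\sum_{j=0}^ra_jy^j,
 \qquad a_j=(-1)^{r-j}\binom rj\frac{c}{n-j},
\end{equation}
and $yF'-nF=c(y-1)^r$. Hence
\begin{equation}\label{eq:zero}
 y(y-1)f'(y)=c\qquad\text{whenever }f(y)=0.
\end{equation}
The product over all zeros is the Hilbert--Stieltjes formula for $\disc(f)$. Suppose now that $f=gh$ with $g,h$ monic and $1\le d\le k/2$. The product over the zeros of $g$ is
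\begin{equation}\label{eq:split}
 |\disc(g)\,\res(g,h)\,g(0)\,g(1)|=c^d .
\end{equation}
In particular, $\delta_p=0$ unless $p\mid c$.

The coefficients of $f$ increase strictly, so by the Enestr\"om--Kakeya theorem every complex zero has $|y|>1$. Let $\rho$ be the largest modulus of a zero. Then
\begin{equation}\label{eq:g0}
 2\le|g(0)|\le\rho^d,
\end{equation}
and likewise $|h(0)|\ge2$.

\subsection{The resultant at a large prime}

Let $\delta_p^0$ denote the part of $\delta_p$ that comes from the residue disc of $0$.

\begin{prop}\label{prop:norm}
If $p>r+1$, then $\delta_p-\delta_p^0\le\log(1+\rho^{n/p})$.
\end{prop}

\begin{proof}
We may assume that $p^\kappa\,\|\,c$ with $\kappa\ge1$. Then $p^\kappa\,\|\,m$ for exactly one $m=n-j$ with $0\le j\le r$. Every $a_i$ with $i\ne j$ is divisible by $p^\kappa$, and $F(1)=0$. Hence
\begin{equation}\label{eq:cong}
 F(y)\equiv y^j(y^m-1)\pmod{p^\kappa}.
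\end{equation}
So a zero that is a unit lies in the disc of some $\zeta$ with $\zeta^{m/p}=1$. By \eqref{eq:obs} the staircase at $\zeta$ is $(t_0,p,p^2,\dots,p^\kappa)$, where $t_0$ is as follows.
\begin{itemize}
\item If $\zeta=1$, then $t_0=r+1$, because $F(1+z)=\binom n{r+1}z^{r+1}+\cdots$. The core consists of the trivial zero.
\item If $\zeta\ne1$ and $v(F(\zeta))=\kappa$, then $t_0=0$.
\item If $\zeta\ne1$ and $v(F(\zeta))>\kappa$, then $t_0=1$, because $\zeta F'(\zeta)=nF(\zeta)+c(\zeta-1)^r$ has valuation $\kappa$.
\end{itemize}

We claim that every zero $y=\zeta(1+z)$ of $g$ satisfies
\begin{equation}\label{eq:key}
 v(h(y))\le v(y^{m/p}-1).
\end{equation}
The right-hand side is at least
\[
 M=\min_{0\le i\le\kappa-1}\bigl(\kappa-1-i+p^iv(z)\bigr).
\]
Let $y\in L_s$. If $s\ge2$, or if $s=1$ and $t_0=1$, then $v(z)=1/(p^s-p^{s-1})$. In this case $M\ge\kappa-s+1/(p-1)$, which is the bound \eqref{eq:single}. In the other cases with $s=1$, we have $v(z)\ge1/p$. Then $M\ge\kappa-1$, which is again the bound \eqref{eq:single}. Finally, a zero of $g$ in the core has $v(z)\ge1$, so $M\ge\kappa$, while $v(h(y))\le v(f'(y))\le\kappa$ by \eqref{eq:zero}. This proves \eqref{eq:key}.

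The product of $y^{m/p}-1$ over all zeros of $g$ is an integer, and it is nonzero because $|y|>1$. Its absolute value is at most $(1+\rho^{n/p})^d$. The proposition follows from \eqref{eq:key}.
\end{proof}

\subsection{The first derivative}

We can now prove Filaseta's conjecture.

\begin{thm}[Main Result]\label{thm:main}
For every $m\ge2$, the polynomial $1+2x+3x^2+\cdots+mx^{m-1}$ is irreducible over $\QQ$.
\end{thm}

\begin{proof}
This is the case $r=1$, $n=m+1$. Here $c=n(n-1)$ and
\[
 F=(y^n-1)-n(y-1)=y(y^{n-1}-1)-(n-1)(y-1).
\]
The degrees with $n\le100$ were checked by computer in \cite{FKP}. Let $n\ge101$, suppose that $f=gh$ as above, and put
\[
 T=\frac nd>2,\qquad \Lambda=\frac{n}{n-1}\log 2n .
\]
At a zero we have $|y|^{n-1}=|n-(n-1)/y|<2n$, so $\log\rho\le\Lambda/n$. By \eqref{eq:g0},
\begin{equation}\label{eq:LT}
 \Lambda\ge T\log2,\qquad\text{that is,}\qquad d\ge\frac{(n-1)\log2}{\log2n}.
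\end{equation}

\emph{Step 1: the local bounds.} Let $p^\kappa\,\|\,c$. The disc of $0$ contains at most one zero, so $\delta_p^0=0$. For $\zeta\ne1$ as in the preceding proof, $v(F(\zeta))=\kappa$, and the staircase is $(0,p,\dots,p^\kappa)$. At $\zeta=1$ it is $(2,p,\dots,p^\kappa)$ for odd $p$, and $(2,4,\dots,2^\kappa)$ for $p=2$. Thus Proposition~\ref{prop:count} applies with $N=n$, and \eqref{eq:count} holds. For odd $p$, Proposition~\ref{prop:norm} gives
\begin{equation}\label{eq:U3}
 \delta_p\le\log(1+e^{\Lambda/p}).
\end{equation}

\emph{Step 2: $c$ has a prime factor greater than $7$.} Since a prime dividing $n-1$ has only one nonunit zero, $g(0)$ and $h(0)$ are coprime. Their product is $n-1$. Taking norms in $y^n=1+n(y-1)$ gives $(\pm g(0))^n\equiv1\pmod n$, and the same for $h(0)$. We now go through \eqref{eq:stormer}.
\begin{itemize}
\item For $n=126$, the number $n-1$ is a prime power, which contradicts $|g(0)|,|h(0)|\ge2$.
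\item For $n=225$ and $n=4375$, one of the constant terms is $\pm7$ or $\pm2$, respectively. The congruence fails modulo $5$.
\item For $n=2401$, one of them is $\pm3$, $\pm25$, or $\pm32$. The congruence fails modulo $7$.
\end{itemize}

\emph{Step 3: the lower bound.} Apply Lemma~\ref{lem:had} to $g$ and to $(y-1)g$, and take the geometric mean. This gives $|\disc(g)g(1)|\le d^d\sqrt{e(d+1)}\,\rho^{d^2}$. By \eqref{eq:split} and \eqref{eq:g0},
\[
 \Delta\ge\log(n-1)+\log T-\frac\Lambda T-\frac\Lambda n-\frac{1+\log(d+1)}{2d}.
\]
Since $\log n=\Lambda-\Lambda/n-\log2$, for any $w$ we obtain
\begin{equation}\label{eq:lower}
 \Delta-w\log c\ge\Bigl(1-2w-\frac1T\Bigr)\Lambda+\log T-(1-2w)\log2-\epsilon,
\end{equation}
where
\[
 \epsilon=(2-2w)\frac{\log2n}{n-1}+(1-w)\log\frac n{n-1}+\frac{1+\log(d+1)}{2d}.
\]

\emph{Step 4: the case $T\le9$.} Take $w=(1-1/T)/2\ge1/4$. Since $n\ge101$, \eqref{eq:LT} gives $d\ge14$. Hence $\epsilon<0.0797+0.0075+0.1325<0.22$, and \eqref{eq:lower} becomes
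\[
 \Delta-w\log c>\log T-\frac{\log2}T-0.22 .
\]
By Step 1 the left-hand side is at most $\sum_{p\mid c}S_p(T,w)$, with $D=c$. By Step 2 this contradicts Lemma~\ref{lem:num}(1).

\emph{Step 5: the case $T>9$.} Take $w=2/5$. Now \eqref{eq:LT} gives $n\ge250$ and $d\ge28$, so $\epsilon<0.111$. Let $\mathcal P$ be as in Lemma~\ref{lem:num}(3). If $p\notin\mathcal P$, then $\delta_p\le\frac25v_p(c)\log p$. This follows from \eqref{eq:count} when $v_p(c)=1$ and from \eqref{eq:U3} when $v_p(c)\ge2$. For $p\in\mathcal P$ we use \eqref{eq:SE}. Therefore
\[
 \Delta-\tfrac25\log c\le\tfrac15\bigl(\tfrac13\Lambda+2.3\bigr)+E(T).
\]
Together with \eqref{eq:lower} and \eqref{eq:LT}, this gives
\[
 E(T)\ge\Bigl(\frac2{15}-\frac1T\Bigr)\Lambda+\log T-0.7097>0.0924\,T+\log T-1.403,
\]
contrary to Lemma~\ref{lem:num}(2).
\end{proof}

\subsection{Higher derivatives}

For general $r$ the small primes may divide several of $n-r,\dots,n$. A cruder use of the layers is enough for them.

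\begin{thm}\label{thm:trunc}
If $n$ is sufficiently large and $n/2<k\le n-2$, then $P_{n,k}$ is irreducible over $\QQ$.
\end{thm}

\begin{proof}
Suppose that $f=gh$ as above. First let $n-k>n^{3/5}$, where we use the argument of \cite{FKP}. By Huxley's theorem on primes in short intervals \cite{Huxley}, there are three primes $p=n-l$ with $k<p<n$. The Newton polygons of the two expansions in \eqref{eq:f} show that over $\QQ_p$ the polynomial $f$ has two irreducible factors, of degrees $l$ and $k-l$. So $d\in\{l,k-l\}$ for three values of $l$, which is impossible.

Now let $r<n^{3/5}$, and put $Q=r\log n$. From \eqref{eq:F} we have $\rho^{k+1}\le2^{r+1}\binom nr$. Hence, for large $n$,
\begin{equation}\label{eq:Q}
 n\log\rho\le2Q,\qquad n/d\le3Q,\qquad\log c\le2Q,
\end{equation}
where the second inequality follows from \eqref{eq:g0}. We have $|g(0)g(1)|\le(2\rho^2)^d$ and $k+1>2d$. So \eqref{eq:split} and Lemma~\ref{lem:had} give
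\begin{equation}\label{eq:Qlower}
 \Delta\ge\log\binom nr-(d+1)\log\rho\ge\Bigl(\frac12-o(1)\Bigr)\log\binom nr-O(r)\ge\frac Q6,
\end{equation}
because $\binom nr\ge n^{2r/5}$.

Let $p\le Q$. Among $n-r,\dots,n$, choose $m=n-j$ with the largest valuation $\kappa$. For $i\ne j$ we have $v(n-i)\le v(j-i)$, so $v(c)\le\kappa$. By \eqref{eq:zero}, every zero $y$ of $g$ has $v(h(y))\le\kappa$. If $p^\kappa\le Q^{12}$, this already gives $\delta_p\le12\log Q$.

Suppose that $p^\kappa>Q^{12}$. Then $v(n-i)=v(j-i)\le\log_pr$ for $i\ne j$, and $v(c)=\kappa-v\bigl(\binom rj\bigr)\ge\kappa-\log_pr$. Thus \eqref{eq:cong} holds modulo $p^\mu$, where $\mu=\kappa-2\lfloor\log_pr\rfloor$. Note that $p^\mu>Q^{10}$ and $\mu\ge\kappa/2$. Choose $s$ with $Q^3\le p^s\le Q^4$, so that $s+2\le\mu$. By \eqref{eq:obs}, $F$ has the staircase $(p^{\kappa-s},\dots,p^\kappa)$ at each $\zeta$. A zero of $g$ in a layer has $v(h(y))\le s$ by \eqref{eq:single}. The cores contain at most $n/Q^3$ zeros in all, and each has $v(h(y))\log p\le\log n\le Q$. By \eqref{eq:Q},
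\[
 \delta_p-\delta_p^0\le4\log Q+3/Q\le12\log Q .
\]

It remains to bound $\delta_p^0$ for these primes and for the primes $p>Q$. In both cases \eqref{eq:cong} holds modulo $p^\mu$ with $\mu\ge\kappa/2$. So a zero of $g$ in the disc of $0$ has $v(y)\ge\mu/r$, and $v(h(y))\le\kappa\le2r\,v(y)$. The same holds for every $p>r+1$. The sum of all these $\delta_p^0$ is therefore at most
\[
 \frac{2r}d\log|g(0)|\le2r\log\rho=o(Q).
\]

The primes $p\le Q/100$ contribute in addition at most $12\,\pi(Q/100)\log Q=(0.12+o(1))Q$ to $\Delta$. The larger primes exceed $r+1$, and only $O(Q/\log Q)$ of them divide $c$. By Proposition~\ref{prop:norm} and \eqref{eq:Q}, each has $\delta_p-\delta_p^0\le\log(1+e^{200})$. Hence $\Delta\le(0.12+o(1))Q$, contrary to \eqref{eq:Qlower}.
\end{proof}

\begin{cor}\label{cor:trunc}
If $n$ is sufficiently large and $(\log n)^3\le k\le n-2$, then $P_{n,k}$ is irreducible over $\QQ$.
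\end{cor}

\begin{proof}
Laishram and Yadav \cite{LY} proved that $P_{n,k}$ is irreducible if $s\ge10$, $k\ge\max(10^6,2s^3)$, and $2k\le n<(k+1)^{s+1}$. With $s=\lfloor(k/2)^{1/3}\rfloor$ this covers $(\log n)^3\le k\le n/2$ for large $n$. Theorem~\ref{thm:trunc} covers the rest.
\end{proof}

\section{Gegenbauer polynomials}\label{sec:geg}

Let $n\ge4$. Up to a constant, $C^{(2)}_{n-2}(\cos\theta)\sin^3\theta$ equals $n\cos n\theta\sin\theta-\sin n\theta\cos\theta$. With $x=e^{2i\theta}$, this is a constant multiple of $e^{-i(n+1)\theta}F(x)$, where
\[
 F(x)=x^nA(x)+B(x),\qquad A=\ell x-\ell',\qquad B=\ell'x-\ell .
\]
Here $(\ell,\ell')=(n-1,n+1)$ for even $n$, and $(\ell,\ell')=(\frac{n-1}2,\frac{n+1}2)$ for odd $n$. In this section we define $f$ by
\[
 F=(x-1)^3f\quad(n\text{ even}),\qquad F=(x-1)^3(x+1)f\quad(n\text{ odd}).
\]
The zeros of $C^{(2)}_{n-2}$ are simple and lie in $(-1,1)$. Hence the zeros of $f$ are simple, lie on the unit circle, and differ from $\pm1$. We put
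\[
 (c,D)=\bigl(n^3-n,\ 2c\bigr)\quad(n\text{ even}),\qquad
 (c,D)=\bigl(\tfrac14(n^3-n),\ c\bigr)\quad(n\text{ odd}).
\]

\subsection{The discriminant of a factor}

Suppose that $f=gh$ nontrivially. The factor $g$ is reciprocal and has even degree $d$. Let $a>0$ be its leading coefficient. If $p\mid\ell$, then $F$ has degree $n$ modulo $p$, so $a$ is coprime to $\ell/a$. Put $T=(n-1)/d$ and $\Lambda=\log(\ell+\ell')$.

\begin{lem}\label{lem:gegsplit}
We have $a\ge2$, $\log a\le\Lambda/T$, and
\begin{equation}\label{eq:geglower}
 \Delta\ge\log c-\log d-2\log a-\eta,\qquad \eta=\frac{2\log a+1+\log(d/2+1)}{d}.
\end{equation}
Moreover, $\delta_p=0$ unless $p\mid c$.
\end{lem}

\begin{proof}
We have $|\res(F,A)|=\ell^n(\ell'^2-\ell^2)$. The last factor is $4n$ for even $n$ and $n$ for odd $n$, so it is coprime to $\ell$. A prime $p\mid\ell$ divides the resultant of $A$ with a factor of $F$ only if it divides the leading coefficient of that factor. Hence $|\res(g,A)|=a^nb$, where $b\mid\ell'^2-\ell^2$.

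If $n$ is odd, the factor $x+1$ accounts for $|A(-1)|=n$, so $b=1$. If $n$ is even, the factor $(x-1)^3$ accounts for $8$, so $b\mid n/2$. In this case $g(-1)$ divides $f(-1)=n/2$, and $A\equiv-(x+1)\pmod n$ gives $a^nb\equiv\pm g(-1)\pmod n$. Therefore $b=|g(-1)|$.

On the unit circle, $\sqrt{\ell\ell'}\,|x-1|\le|A(x)|\le\ell+\ell'$. The upper bound gives $a^{n-1}\le(\ell+\ell')^d$. If $a=1$, the lower bound gives $b\ge\ell\ell'>n/2$, which is false.

A direct calculation shows that $xA(x)F'(x)=-c(x-1)^2$ at the zeros of $F$. Multiply this over the zeros of $g$, and insert the value of $\res(g,A)$. For both parities of $n$ the result is
\[
 a^2\,|\disc(g)\,\res(g,h)\,g(1)\,g(-1)|=c^d .
\]
Lemma~\ref{lem:had}, applied to $g$ and to $(x^2-1)g$, gives $|\disc(g)g(1)g(-1)|\le a^{2d}d^d\,e\,(d/2+1)$. This proves \eqref{eq:geglower}.
\end{proof}

\subsection{The layers}

\begin{lem}\label{lem:geglayers}
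If $p^\kappa\,\|\,D$, then \eqref{eq:count} holds with $T=(n-1)/d$.
\end{lem}

\begin{proof}
Put $F_0=F$ for even $n$ and $F_0=2F$ for odd $n$. Then
\[
 F_0=M(x-1)(x^n+1)-u_M(x)(x^M-1),
\]
where $u_M=2x,\ x+1,\ 2$ for $M=n-1,\ n,\ n+1$, respectively. Take for $M$ the one of these three numbers with the largest valuation. Every disc with two or more zeros is the disc of some $\zeta$ with $\zeta^M=1$. At $\zeta$ the constant term of $F_0$ is $M(\zeta-1)(\zeta^n+1)$. At $\zeta=1$ we have $F(1+z)=\frac{c}{6}z^3+\cdots$ for even $n$ and $F(1+z)=\frac c3z^3+\cdots$ for odd $n$. Also $F'(-1)=1-n^2$ for odd $n$. With \eqref{eq:obs}, these give the staircases
\[
\begin{array}{lll}
 p\text{ odd} & \zeta\ne\pm1 & (0,p,\dots,p^\kappa)\\
 & \zeta=1 & (3,p,\dots,p^\kappa),\text{ or }(3,9,\dots,3^\kappa)\text{ if }p=3\\
 & \zeta=-1,\ M=n\pm1 & (1,p,\dots,p^\kappa)\\
 & \zeta=-1,\ M=n & (0,p+1,\dots,p^\kappa+1)\\[2pt]
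 p=2,\ n\text{ odd} & \zeta\ne1 & (0,4,8,\dots,2^{\kappa+1})\\
 & \zeta=1 & (3,4,8,\dots,2^{\kappa+1})\\[2pt]
 p=2,\ n\text{ even} & \zeta\ne1 & (0,1,2,4,\dots,2^{\kappa-1})\\
 & \zeta=1 & (3,5,9,\dots,2^{\kappa-1}+1).
\end{array}
\]
For the last two rows we use $F=2n(x-1)+(x^n-1)A(x)$. The shifts by one in the fourth and last rows come from the single zero of $x+1$ or of $A$ in the disc.

The cores contain only the trivial zeros, so conditions (1) and (2) of Proposition~\ref{prop:count} hold. For condition (3), we discard the triple zero at $1$. The number of zeros of $f$ preceding the $i$th layers from the end is then at most $M/p^i-2$, except in the last two rows, where it is at most $n/2^i-1$. Both numbers are at most $(n-1)/p^i$.
\end{proof}

\subsection{Irreducibility}

\begin{thm}\label{thm:gutkin}
For every $n\ge4$, the polynomial $(n-1)(x^{n+1}-1)-(n+1)(x^n-x)$ is irreducible over $\QQ$ after division by $(x-1)^3$ if $n$ is even, or by $(x-1)^3(x+1)$ if $n$ is odd.
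\end{thm}

\begin{proof}
Suppose that $f=gh$. First let $n\ge51$, and take $d\le\frac12\deg f$, so that $T\ge2$. We have $a\ge2$, and $a\ge3$ for even $n$. So $\log a\le\Lambda/T$ gives $d\ge10$, and then $\eta\le0.183+0.280<0.47$. From \eqref{eq:geglower}, for $w\ge0$,
\[
 \Delta-w\log D\ge\Bigl(2-\frac2T-3w\Bigr)\log n+\log T-\gamma\log2-0.47,
\]
where $\gamma=w+2/T$ for even $n$ and $\gamma=2-2w$ for odd $n$. By Lemma~\ref{lem:geglayers}, the left-hand side is at most $\sum_{p\mid D}S_p(T,w)$.

If $T\le9$, take $w=(1-1/T)/2$. The coefficient of $\log n$ is then $w\ge1/4$, and $\gamma\le1+1/T$. So the right-hand side exceeds $\log T-(\log2)/T-0.19$. By \eqref{eq:stormer}, $D$ has a prime factor greater than $7$. This contradicts Lemma~\ref{lem:num}(1).

If $T>9$, take $w=1/2$, so that $\gamma\le1$. Since $\log n\ge\Lambda-\log2\ge(T-1)\log2$, the right-hand side exceeds $0.19\,T+\log T-1.36$. This contradicts \eqref{eq:SE} and Lemma~\ref{lem:num}(2).

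Now let $n\le50$. Both factors have leading coefficient at least $2$, so $\ell$ is not a prime power. This leaves $n=49$ and the fifteen values below. In each case $\ell$ has two prime factors, and we let $g$ be the factor with the smaller leading coefficient $a$. Lemma~\ref{lem:geglayers} gives $\Delta\le\log(D/\rad D)$. We have $a^{2/d}\le e^{2\Lambda/(n-1)}<1.6$. For $2\le d\le n-4$ we also have $d\,\bigl(e(d/2+1)\bigr)^{1/d}\le d+5\le n+1$. Hence \eqref{eq:geglower} implies
\[
 R:=(c/D)\rad D\le1.6\,a^2(n+1).
\]
This fails in every column of the table.
\[
\setlength{\arraycolsep}{3.5pt}
\begin{array}{c|ccccccccccccccc}
n&13&16&21&22&25&29&31&34&36&37&40&41&43&45&46\\ \hline
a&2&3&2&3&3&2&3&3&5&2&3&4&3&2&5\\
R&546&255&2310&5313&390&6090&930&19635&3885&4218&7995&8610&19866&7590&16215
\end{array}
\]
For $n=49$, the $7$-adic staircase $(3,7,49)$ forces a factor of degree $4$. But Lemma~\ref{lem:gegsplit} shows that both factors have degree at least $48\log3/\log49>13$.
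\end{proof}

\begin{cor}\label{cor:geg}
For every $j\ge1$, the polynomials $C^{(2)}_{2j}(t)$ and $C^{(2)}_{2j+1}(t)/t$ are irreducible over $\QQ$.
\end{cor}

\begin{proof}
Let $\cos\theta\ne0$ be a zero of $C^{(2)}_{n-2}$, and let $x=e^{2i\theta}$. By Theorem~\ref{thm:gutkin}, the field $\QQ(x+1/x)$ has degree $\frac12\deg f$. It suffices to show that $4\cos^2\theta=(x+1)^2/x$ is not a square in it. Since $f$ is irreducible, we may take for $x$ any $p$-adic zero of $f$.

If $n$ is not a power of $2$, there is an odd prime $p$ that divides an even number $M\in\{n-1,n,n+1\}$. Take $x$ in the first layer at $\zeta=-1$, of size $e=p\pm1$. This layer is stable under $x\mapsto1/x$, so $K(x+1/x)$ has degree $e/2$ over $K$. Its valuations lie in $(2/e)\ZZ$, while $v(\cos\theta)=1/e$.

If $n$ is a power of $2$, then $n-1\equiv3\pmod4$, so some $v_p(n-1)$ is odd. The nonintegral zero $x$ lies in $\QQ_p$, and $(x+1)^2/x$ has the odd valuation $-v_p(n-1)$.
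\end{proof}

\section{Final remarks}

Theorems~\ref{thm:main} and~\ref{thm:gutkin} hold without exceptions. Theorem~\ref{thm:trunc} is asymptotic, and we have not computed its threshold. The conjecture on truncated binomials is not settled here for $k<(\log n)^3$. In that range the zeros have large height, and the problem becomes one about integer points on curves of growing genus.

The method needs a product formula for the derivative at a zero and a congruence to a polynomial $x^m-1$. Both are available for Borisov's trinomials $bx^{b+c}-(b+c)x^b+c$ \cite{Borisov}, which makes them a natural next case. It would also be interesting to find the Galois groups of the polynomials in Theorems~\ref{thm:main} and~\ref{thm:gutkin}.

\appendix

\section{Proof of the numerical inequalities}\label{sec:app}

We prove Lemma~\ref{lem:num}. Let $\vartheta$ and $\psi$ be Chebyshev's functions. We use the bounds $\vartheta(x)<1.01624\,x$ and $\psi(x)-\vartheta(x)<1.4262\sqrt x$ of Rosser and Schoenfeld \cite{RS}. In the tables, the quantities to be bounded are rounded up and the bounds are rounded down.

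\subsection*{Part (1)}
Fix $D$, and multiply the inequality by $\tau=1/T$. The left-hand side becomes
\[
 \sum_{p\mid D}\Bigl(\sum_{i=1}^{\kappa_p-1}\min(\tau,p^{-i})-\frac{\kappa_p}2\,\tau(1-\tau)\Bigr)\log p,
\]
which is convex in $\tau$ while $T$ stays between consecutive prime powers. The right-hand side becomes $\tau\log(1/\tau)-\tau^2\log2-0.22\,\tau$, which is concave. So it suffices to check $T=2,3,4,5,7,8,9$.

For any exponent $\kappa_p$,
\[
 S_p\le X_p:=\Bigl(\sum_{i\ge1}\bigl(\min(1,T/p^i)-w\bigr)^+-w\Bigr)^+\log p .
\]
For $p\ge11$ and these values of $T$, we have $S_p\le Y:=\max(-w,\,T/11-2w)\log11<0$. At least one such prime divides $D$. The table completes the proof.
\[
\begin{array}{c|ccccc|c|c}
T&X_2&X_3&X_5&X_7&Y&\text{sum}&\log T-(\log2)/T-0.22\\ \hline
2&0.520&0.184&0&0&-0.599&0.105&0.126\\
3&0.549&0.367&0&0&-0.799&0.117&0.647\\
4&0.694&0.351&0.081&0&-0.899&0.227&0.993\\
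5&0.711&0.391&0.322&0&-0.828&0.596&1.250\\
7&0.811&0.541&0.230&0.278&-0.529&1.331&1.626\\
8&0.910&0.634&0.202&0.244&-0.354&1.636&1.772\\
9&0.930&0.733&0.179&0.217&-0.169&1.890&1.900
\end{array}
\]

\subsection*{Part (2)}
The function $E$ is convex between consecutive prime powers $p^i$ with $i\ge2$, and the bound is concave. So the range $9\le T\le64$ follows from these values.
\[
\begin{array}{c|ccccccc}
T&9&16&25&27&32&49&64\\ \hline
E(T)&1.604&2.575&3.930&4.149&4.510&5.606&6.519\\
0.0924\,T+\log T-1.403&1.625&2.847&4.125&4.387&5.019&7.016&8.669
\end{array}
\]
In general,
\[
 E(T)=\int_{2/5}^1(\psi-\vartheta)(T/u)\,du<1.05\sqrt T .
\]
At $T=64$ this is $8.4$, and for $T\ge64$ it grows more slowly than the bound.

\subsection*{Part (3)}
Let $P$ be the largest element of $\mathcal P$. If $P=3$, the sum is $\log6<2.3$. If $P\ge5$, then $\Lambda>P\log(P^{4/5}-1)$, so it suffices to show that
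\[
 \vartheta(P)\le\tfrac13P\log(P^{4/5}-1)+2.3 .
\]
For $P\ge53$ this holds because $\frac13\log(P^{4/5}-1)>1.04$. The primes $5\le P\le47$ are checked directly. The closest cases are $P=7$, with $5.348<5.379$, and $P=13$, with $10.311<10.595$. \qed

\end{document}
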